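\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbf{R}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\bP}{\boldsymbol{P}}
\newcommand{\bE}{\boldsymbol{E}}
\newcommand{\X}{\boldsymbol{X}}
\newcommand{\CM}{\mathfrak{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\ep}{\epsilon}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title[H\"ormander's theorem for arbitrary roughness]
{Smoothness and asymptotic expansion of the density for hypoelliptic rough differential equations of arbitrary roughness}
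\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove H\"ormander's theorem for differential equations driven by an adapted rough path whose components lie in a finite Wiener chaos. The H\"older exponent may be any positive number, and non-degeneracy is required of the first level only. The theorem applies to fractional Brownian motion with every Hurst parameter, including those below the threshold $1/4$, and to Hermite processes of every order. For self-similar drivers we also obtain the full off-diagonal short time expansion of Ben Arous type. The proof needs no moments of the Jacobian, no complementary Young regularity and no Norris lemma. It rests instead on a small ball estimate for polynomial Wiener functionals, applied to the signature near the terminal time.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the rough differential equation (RDE)
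\begin{equation}\label{rde}
dy_t=\sum_{i=1}^dV_i(y_t)\,dX^i_t+V_0(y_t)\,dt
\qquad\text{with}\qquad y_0=a\in\R^n,
\end{equation}
where $X$ is a random path enhanced to a rough path $\X$. There are two basic questions. Does H\"ormander's condition give $y_t$ a smooth density $p_t(a,a')$? If so, how does this density behave as $t\searrow0$?

Both have been studied in depth for fractional Brownian motion (fBm) with Hurst parameter $H$. Smoothness was proved by Baudoin and Hairer \cite{BH} for $H>1/2$, by Hairer and Pillai \cite{HP} for $H>1/3$, and by Cass, Hairer, Litterer and Tindel \cite{CHLT} for $H>1/4$ and a class of other Gaussian processes; see also \cite{CF,Ina14}. The off-diagonal expansion of Ben Arous \cite{BA} and Watanabe \cite{Wat} was carried over to elliptic equations in \cite{BO,Ina16}. Inahama and Naganuma \cite{IN} proved it for hypoelliptic equations with $1/4<H\le1/2$. Varadhan estimates and local lower bounds are in \cite{BOZ,GOT}.

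All of this stops at $H=1/4$, where the piecewise linear approximations begin to diverge \cite{CQ}. Yet rough paths above fBm exist for every $H$ \cite{LV,Unt,NT}, so \eqref{rde} still makes sense. What is lost is the method. For $H>1/4$, Cameron--Martin paths can be integrated against the noise in Young's sense. This gives the formula for the Malliavin derivative of $y_t$ to which a Norris type lemma is applied, and it gives the moments of the Jacobian \cite{CLL}. For $H\le1/4$ neither argument is available, and a perturbation of the noise at one time may change the higher levels of the lift at all later times. We know of no result on the density in this range for general non-commuting vector fields. The method also relies on the driver being Gaussian. Malliavin calculus and densities for equations driven by chaos processes were taken up only recently \cite{LNN}.

Our purpose is to remove both restrictions. Theorem~\ref{main} gives a smooth density, wherever $V_1,\dots,V_d$ are bracket generating, for an adapted rough path which lies in a finite Wiener chaos and has any positive H\"older exponent $\alpha$. If $X$ is Gaussian, the only further hypothesis is
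\begin{equation}\label{lnd}
\operatorname{Cov}(X_t\mid\cF_s)\ge c\,(t-s)^{2\beta}I\quad(s<t)
\qquad\text{for some $c>0$ and $\beta<2\alpha$.}
\end{equation}
No non-degeneracy is asked of the higher levels. This matters for $H\le1/4$, because there is no canonical lift to prefer. Adaptedness cannot be dropped and the constant $2\alpha$ cannot be increased (Remark~\ref{sharp}). Theorem~\ref{exp} then extends the expansion of \cite{IN} to every $H\in(0,1/2]$ and to Hermite processes.

Theorem~\ref{main} is new even for canonical Gaussian rough paths, since it dispenses with the complementary Young regularity, the two-sided non-determinism and the sign condition on conditional covariances of \cite{CHLT}. On the other hand, \cite{CHLT,IN} allow brackets with the drift and impose H\"ormander's condition at the starting point. We allow a drift, but we do not use it in the brackets, and we impose the condition at the end point.

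The proof has three steps. First, to estimate the Fourier transform of the law at frequency $\lambda$, we use only the last $\delta$ units of time, where $\delta$ is a small negative power of $\lambda$. There $y_t$ is replaced by a Taylor polynomial in the signature $S$. Working on a short final interval goes back to \cite{DF,BC}, and the use of the signature to \cite{KS,GOT}. Second, we perturb the noise at many widely separated scales before time $t$. For mixed derivatives in these directions, $S$ behaves like a product of exponentials, whatever the lift. A non-vanishing bracket then produces a large, almost diagonal block in a higher derivative of $S^{-1}DS$. Third, such a block forces a small ball estimate of high order. For this we use the differencing method of Weyl and Birch \cite{Bir}. The third step is close in spirit to the superconvergence theorem of Herry, Malicet and Poly \cite{HMP}, which also derives negative moments from high rank. We need a version whose exponents do not depend on the degree of the polynomial, and we prove it directly.

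Section~\ref{sec2} states the results and Section~\ref{sec3} collects preliminaries. The small ball estimate is proved in Section~\ref{sec4}, Theorem~\ref{main} in Section~\ref{sec5} and Theorem~\ref{exp} in Section~\ref{sec6}. Section~\ref{sec7} treats examples, and Appendix~\ref{app} contains a lemma of multilinear algebra.

Throughout, $\N=\{0,1,\dots\}$, and $C$ is a constant which may change from line to line. We write $O(\delta^\infty)$ for a quantity which is $O(\delta^q)$ for every $q$. A family of events is \emph{overwhelming} if the complements have probability $O(\delta^\infty)$. Vector fields act on functions as first order operators.

\section{Setting and main results}\label{sec2}

\subsection{Setting}
Let $(\Omega,\CM,\bP)$ be an abstract Wiener space with generic element $w$, and let $D$ be the $\CM$-derivative. For a separable Hilbert space $K$, let $\cP_\ell(K)$ be the sum of the $K$-valued Wiener chaoses of order at most $\ell$. Its elements are called \emph{polynomials}. We fix an increasing family $(\CM_t)_{0\le t\le1}$ of closed subspaces of $\CM$, and let $\cF_t$ be the completed $\sigma$-field generated by $\langle h,w\rangle$, $h\in\CM_t$.

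Let $0<\alpha<1$. Let $\X=(\X^1,\dots,\X^{\lfloor1/\alpha\rfloor})$ be almost surely a weakly geometric $\alpha$-H\"older rough path over $\R^d$ on $[0,1]$, and put $X_t=\X^1_{0,t}$. The vector fields $V_0,\dots,V_d$ on $\R^n$ are of class $C_b^\infty$, so \eqref{rde} has a unique solution \cite{FV}. We denote by $\cO$ the open set of points at which $V_1,\dots,V_d$ and their iterated brackets span $\R^n$.

\subsection{Assumptions}
The first two assumptions concern the driver only.

\medskip\noindent\textbf{(A1)} There is $\ell$ such that every $\X^k_{s,t}$ is an $\cF_t$-measurable element of $\cP_\ell$.

\medskip\noindent\textbf{(A2)} There are $\beta\in(0,2\alpha)$ and closed subspaces $\mathfrak K_{t,\delta}\perp\CM_{t-\delta}$, $0<\delta\le t\le1$, with the following properties.
\begin{enumerate}
\item[(i)] Let $\Gamma_{t,\delta}$ be the Gram matrix of the projections of $DX^1_t,\dots,DX^d_t$ onto $\mathfrak K_{t,\delta}$. Then $\bP(\lambda_{\min}(\Gamma_{t,\delta})<\delta^{2\beta})=O(\delta^\infty)$ uniformly in $t$.
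\item[(ii)] $D^2X_t$ vanishes on $\mathfrak K_{t,\delta}\times\mathfrak K_{t,\delta'}$ whenever $\delta'\le\delta/2$.
\end{enumerate}

\begin{remark}\label{gauss}
Suppose that $X_t\in\cP_1$ for all $t$, and take $\mathfrak K_{t,\delta}=\CM_{t-\delta}^\perp$. Then (ii) is automatic and $\Gamma_{t,\delta}=\operatorname{Cov}(X_t\mid\cF_{t-\delta})$. So \eqref{lnd} implies (A2), with a slightly larger $\beta$.
\end{remark}

The remaining assumptions are used only for the short time asymptotics.

\medskip\noindent\textbf{(A3)} There are $H>0$ and an integer $m\ge\max(1,2H)$ such that $\X^k_{s,t}\in\cP_{mk}$ and $\X^k_{s,t}(-w)=(-1)^{mk}\X^k_{s,t}(w)$ a.s. Moreover, for $0<c\le1$ the families $(\X^k_{cs,ct})_{k,s,t}$ and $(c^{kH}\X^k_{s,t})_{k,s,t}$ have the same law.

\medskip
Under (A3) the derivative $D^{mk}\X^k_{s,t}$ is deterministic. For $h\in\CM$ we define
\[
\X[h]^k_{s,t}=\frac1{(mk)!}D^{mk}\X^k_{s,t}(h,\dots,h).
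\]
Let $\Phi(h)$ be the value at time $1$ of the solution of \eqref{rde} driven by $\X[h]$, with $V_0$ omitted. We show in Section~\ref{sec6} that $\X[h]$ is a rough path and that $\Phi$ is smooth. For the canonical lift of fBm, $\Phi$ is the usual skeleton. Put
\[
E=\inf\{\|h\|^2/2 \mid \Phi(h)=a'\}.
\]

\noindent\textbf{(A4)} $E$ is finite and is attained at finitely many $\gamma\in\CM$. At each of them $D\Phi(\gamma)$ is onto, so that $\gamma=D\Phi(\gamma)^*\nu$ for a Lagrange multiplier $\nu\in\R^n$. Moreover
\[
\|g\|^2>\nu\cdot D^2\Phi(\gamma)(g,g)\qquad\text{for all }g\in\ker D\Phi(\gamma)\setminus\{0\}.
\]

With a single minimizer, these are the three conditions on the minimizer in \cite{IN}.

\subsection{Statement of the main results}

\begin{theorem}\label{main}
Assume {\rm(A1)} and {\rm(A2)}. For every $t\in(0,1]$, the restriction to $\cO$ of the law of $y_t$ has a smooth density $p_t(a,\cdot)$. For every $\chi\in C_c^\infty(\cO)$ and $j\in\N$ there are $C,\mu>0$ such that
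\begin{equation}\label{poly}
\|\chi\,p_t(a,\cdot)\|_{C^j}\le Ct^{-\mu}\qquad(0<t\le1).
\end{equation}
\end{theorem}

Under (A3) we put $\kappa=m/H-2\ge0$, and we let $0=\lambda_0<\lambda_1<\cdots$ be the elements of $\N+\kappa\N$. For $m=1$ this is the index set of \cite{IN}.

\begin{theorem}\label{exp}
Assume {\rm(A1)--(A3)}, let $a'\in\cO$, and put $\ep=t^{H/m}$.
\begin{enumerate}
\item We have $\limsup_{t\searrow0}\ep^2\log p_t(a,a')\le-E$.
\item If {\rm(A4)} also holds, there are $c_0>0$ and $c_1,c_2,\ldots\in\R$ such that
\[
p_t(a,a')\sim\exp\Bigl(-\frac E{\ep^2}\Bigr)\frac1{\ep^n}
\bigl\{c_0+c_1\ep^{\lambda_1}+c_2\ep^{\lambda_2}+\cdots\bigr\}
\qquad\text{as }t\searrow0.
\]
\end{enumerate}
\end{theorem}

The assumptions are verified in Section~\ref{sec7}, with the following outcome.

\begin{corollary}\label{cor}
\begin{enumerate}
\item Let $X$ be an fBm with any $H\in(0,1)$. Theorem~\ref{main} holds for every lift which is $\alpha$-H\"older for some $\alpha>H/2$ and satisfies {\rm(A1)} for the natural filtration. Such lifts exist for all $H$.
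\item Theorem~\ref{exp} holds, with $m=1$, for the Nualart--Tindel lift of fBm when $0<H<1/2$, and for the canonical lift when $1/4<H\le1/2$.
\item Both theorems hold if the components of $X$ are independent Hermite processes of order $m\ge2$ and index $H\in(1/2,1)$.
\end{enumerate}
\end{corollary}

\section{Preliminaries}\label{sec3}

\subsection{Polynomials}
We use the following standard facts \cite{Jan,Nua}. For $F\in\cP_\ell(K)$, $j\in\N$ and $r<\infty$,
\begin{equation}\label{hyper}
\|D^jF\|_{L^r}\le C_{\ell,r}\|F\|_{L^2}.
\end{equation}
The space $\cP_\ell(K)$ is closed under convergence in probability, and a subset which is bounded in probability is bounded in $L^2$. If $F$ is $\cF_s$-measurable, then $D_hF=0$ for $h\perp\CM_s$.

For any countable family of polynomials, we choose versions such that
\begin{equation}\label{taylor}
F(w+h)=\sum_j\frac1{j!}D^jF(w)(h,\dots,h)\qquad\text{for all }h\in\CM
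\end{equation}
holds for these polynomials and their derivatives, on an $\CM$-invariant set of full measure. To obtain them, condition on the first $J$ coordinates in an orthonormal basis. The resulting functions are ordinary polynomials, and one takes the set where they and all their derivatives converge as $J\to\infty$.

We also use Borell's inequality \cite{Bor}. If $\bP(\mathcal A)\ge1/2$, then outside an event of probability at most $e^{-R^2/2}$ one can write $w=w_0+h$ with $w_0\in\mathcal A$ and $\|h\|\le R$.

\subsection{The signature and the Euler estimate}
Let $\alpha_0$ be the given H\"older exponent. From now on $\alpha$ denotes a slightly smaller number, with $\lfloor1/\alpha\rfloor=\lfloor1/\alpha_0\rfloor$ and $\beta<2\alpha$.

Let $T^N$ be the tensor algebra on the letters $e_0,\dots,e_d$, truncated at level $N$. Let $S_{s,t}=\sum_vS^v_{s,t}\,v$ be the signature of the Young pairing of $\X$ with time, where $e_0$ corresponds to time and $v$ runs over words. Each $S^v_{s,t}$ is an almost sure limit of polynomials of bounded degree in increments of $\X$ inside $[s,t]$. Hence it is an $\cF_t$-measurable polynomial, whose degree is bounded in terms of $v$. The ratios $S^v_{s,t}/|t-s|^{\alpha_0|v|}$ are almost surely bounded, so
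\begin{equation}\label{sig}
\|D^jS^v_{s,t}\|_{L^r}\le C|t-s|^{\alpha_0|v|}.
\end{equation}
By Kolmogorov's criterion, the $\alpha$-H\"older norm of $\X$ has all moments.

For $v=e_{i_1}\cdots e_{i_k}$ put $V_v=V_{i_1}\cdots V_{i_k}$, and extend linearly. This is an algebra homomorphism, so it sends brackets to brackets. Let $g$ be smooth with bounded derivatives of every positive order. The Euler estimate \cite[Corollary~10.15]{FV}, applied to the RDE for $(y,g(y))$, gives for all $N\in\N$ and $r<\infty$
\begin{equation}\label{euler}
\Bigl\|g(y_t)-\sum_{|v|\le N}S^v_{s,t}V_vg(y_s)\Bigr\|_{L^r}\le C|t-s|^{\alpha(N+1)}.
\end{equation}
This is the only estimate for RDEs needed in the proof of Theorem~\ref{main}.

\subsection{Smooth families of rough paths}
The next lemma is used in Section~\ref{sec6}. Its proof is the approximate flow argument of \cite{Dav,Bai}, carried out in $C^j$.

\begin{lemma}\label{smooth}
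Let $U$ be a convex open subset of a Hilbert space. Let $\boldsymbol x(u)$, $u\in U$, be weakly geometric $\alpha$-H\"older rough paths and let $c\colon U\to\R$. Suppose that for every $j$
\[
\|\boldsymbol x^k_{s,t}\|_{C^j(U)}\le A_j|t-s|^{k\alpha},\qquad\|c\|_{C^j(U)}\le A_j.
\]
Then the value at time $1$ of the solution driven by $\boldsymbol x(u)$, with drift $c(u)V_0$, is smooth in $u$. Its derivatives are bounded in terms of the $A_j$, $\alpha$ and the vector fields.
\end{lemma}

\begin{proof}
Define maps of $U\times\R^n$ by
\[
\mu_{s,t}(u,x)=\Bigl(u,\ x+c(u)(t-s)V_0(x)+\sum_{1\le|v|\le1/\alpha}\boldsymbol x^v_{s,t}(u)V_v\id(x)\Bigr).
\]
Let $\|\cdot\|_j$ be the maximum of the sup norms of the derivatives of order at most $j$, and let $\theta=\alpha(\lfloor1/\alpha\rfloor+1)\in(1,1+\alpha]$. For $s<r<t$,
\[
\|\mu_{s,t}-\id\|_{j+1}\le C|t-s|^\alpha,\qquad
\|\mu_{r,t}\circ\mu_{s,r}-\mu_{s,t}\|_j\le C|t-s|^\theta.
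\]
To see the second bound, expand in $x$. For each $u$ the terms of low order cancel, by the Chen and shuffle relations. Each remaining term is a $C^j$-bounded function times a product of increments of total H\"older order at least $\theta$.

Let $\mu^i_{s,t}$ be the composition of the maps $\mu$ over $2^i$ equal subintervals of $[s,t]$. We claim that $\|\mu^i_{s,t}-\mu_{s,t}\|_j\le C_0|t-s|^\theta$ for $t-s\le\delta_0$. With $r$ the midpoint,
\[
\mu^{i+1}_{s,t}-\mu_{s,t}=(\mu^i_{r,t}-\mu_{r,t})\circ\mu^i_{s,r}
+(\mu_{r,t}\circ\mu^i_{s,r}-\mu_{r,t}\circ\mu_{s,r})
+(\mu_{r,t}\circ\mu_{s,r}-\mu_{s,t}).
\]
If the claim holds for $i$, the norm of the right-hand side is at most
\[
\bigl\{2^{1-\theta}(1+o(1))C_0+C\bigr\}|t-s|^\theta,
\]
where $o(1)\to0$ as $\delta_0\to0$ with $C_0$ fixed. Choosing $C_0$ large and then $\delta_0$ small closes the induction. Hence $\|\mu^i_{0,1}-\id\|_j$ is bounded in $i$. These Euler approximations converge pointwise to the solution. The limit therefore inherits the bounds on derivatives of order less than $j$, and $j$ is arbitrary.
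\end{proof}

\section{A small ball estimate for polynomials}\label{sec4}

In this section we show that a polynomial is very unlikely to be small if one of its derivatives contains a large, almost diagonal block.

\begin{definition}
Let $k\in\N$, $M\ge1$ and $0<\sigma\le1$. A $k$-linear map $B\colon\CM^k\to K$ \emph{has an $(M,\sigma)$-diagonal} if there are vectors $g_j\in K$ and $h^b_j\in\CM$ ($1\le j\le M$, $1\le b\le k$), all of norm at most $1/\sigma$, such that
\[
\bigl|\langle g_j,B(h^1_{j_1},\dots,h^k_{j_k})\rangle-\mathbf 1_{\{j_1=\dots=j_k=j\}}\bigr|<\frac1{2M^k}
\qquad\text{for all }j,j_1,\dots,j_k.
\]
\end{definition}

\begin{proposition}\label{ball}
For integers $k\ge0$ and $q\ge1$ there is $M=M(k,q)$ with the following property. If $F\in\cP_\ell(K)$, $\|F\|_{L^2}\le1$ and $0<\ep\le(\sigma/2)^{8(k+1)^2}$, then
\[
\bP(\|F\|\le\ep)\le\bP\bigl(D^kF\text{ has no $(M,\sigma)$-diagonal}\bigr)+C\ep^q.
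\]
The constant $C$ depends only on $k$, $q$ and $\ell$.
\end{proposition}

It is essential that $M$ and the admissible range of $\ep$ do not depend on $\ell$.

\begin{proof}
If $k=0$, a diagonal gives $\|F\|>\sigma/2\ge\ep$. Let $k\ge1$, and put
\[
J=2^{k+3}k(k+1)q,\qquad M=kJ^k+1,\qquad\rho=\ep^{1/(k+1)}.
\]

\emph{Step 1: resampling.} Let $w_0$ and $w'$ be independent with law $\bP$. Then $w=\sqrt{1-\rho^2}\,w_0+\rho w'$ has law $\bP$. Mehler's formula gives $\|D^kF(w)-D^kF(w_0)\|_{L^2}\le C\rho$. By \eqref{hyper}, outside an event of probability $O(\rho^\infty)$ we have
\begin{equation}\label{good}
\|D^kF(w)-D^kF(w_0)\|\le\rho^{1/2},\qquad\max_i\|D^iF(w)\|\le\rho^{-1/4}.
\end{equation}
It is thus enough to fix $w_0$ such that $D^kF(w_0)$ has an $(M,\sigma)$-diagonal, and to bound by $C\ep^q$ the conditional probability that both $\|F(w)\|\le\ep$ and \eqref{good} hold.

\emph{Step 2: choice of directions.} For $x^1,\dots,x^k\in\R^M$ put
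\[
T_i(x^1,\dots,x^k)=\Bigl\langle g_i,D^kF(w_0)\Bigl(\sum_jx^1_jh^1_j,\dots,\sum_jx^k_jh^k_j\Bigr)\Bigr\rangle.
\]
These forms satisfy the hypothesis of Lemma~\ref{tri}. Let $u^b_j$ and $i_j$, $1\le j\le J$, be the vectors and indices which it provides. The vectors $\hat h^b_j=\sum_i(u^b_j)_ih^b_i$ have norm at most $M/\sigma$. With independent standard Gaussian variables $\xi^b_j$ and $c=1/(2M\sqrt{kJ})$, put
\[
z^b=c\sigma\sum_{j\le J}\xi^b_j\hat h^b_j,\qquad\xi^b=(\xi^b_j)_{j\le J}.
\]
The covariance of $\sum_bz^b$ has trace at most $1/4$. So we may realize $w'$ as $w''+\sum_bz^b$, with $w''$ Gaussian and independent of $\xi$. Fix $w''$ as well. Then $w$ is a function of $\xi=(\xi^1,\dots,\xi^k)$. Let $\mathcal A$ be the set of $\xi$ for which $\|F(w)\|\le\ep$, \eqref{good} and $|\xi|\le\rho^{-1/(4k+4)}$ all hold. The last condition fails with probability $O(\rho^\infty)$, so it remains to prove $\bP(\xi\in\mathcal A)\le C\ep^q$.

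\emph{Step 3: differencing.} Let $\tilde\xi$ be an independent copy of $\xi$. Consider the $2^k$ points whose $b$-th block is either $\xi^b$ or $\tilde\xi^b$. Applying the Cauchy--Schwarz inequality once in each block gives
\begin{equation}\label{box}
\bP(\xi\in\mathcal A)^{2^k}\le\bP(\text{all $2^k$ points lie in }\mathcal A).
\end{equation}
Assume that they all lie in $\mathcal A$. Put $d^b=\tilde z^b-z^b$, so that $\|d^b\|\le C\rho^{-1/(4k+4)}$. By \eqref{taylor} and \eqref{good},
\[
\sum_{I\subset\{1,\dots,k\}}(-1)^{k-|I|}F\Bigl(w+\rho\sum_{b\in I}d^b\Bigr)
=\rho^kD^kF(w)(d^1,\dots,d^k)+O(\rho^{k+1/2}).
\]
The left-hand side has norm at most $2^k\ep=2^k\rho^{k+1}$. Using \eqref{good} once more, we obtain $\|D^kF(w_0)(d^1,\dots,d^k)\|\le C\rho^{1/4}$. We pair this with $g_{i_j}$ and write $s=\tilde\xi-\xi$. Since $\rho^{1/8}\le\sigma^{k+1}$, the result is
\begin{equation}\label{Qj}
|Q_j(s)|\le C\sigma^{-k-1}\rho^{1/4}\le C\rho^{1/8}\qquad(1\le j\le J),
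\end{equation}
where $Q_j(s)=T_{i_j}(\sum_{j'}s^1_{j'}u^1_{j'},\dots,\sum_{j'}s^k_{j'}u^k_{j'})$.

\emph{Step 4: successive integration.} By Lemma~\ref{tri}, $Q_j$ depends only on the $s^b_{j'}$ with $j'\le j$. It is affine in each of $s^1_j,\dots,s^k_j$, and the coefficient of their product has modulus at least $1/2$.

Any such polynomial $Q$ in $k$ independent $N(0,2)$ variables satisfies $\bP(|Q|\le\eta)\le C_k\eta^{1/k}$. This is clear for $k=1$. For $k>1$, write $Q=s^kQ'+Q''$. By induction, $|Q'|\le\eta^{(k-1)/k}$ has probability at most $C\eta^{1/k}$. Otherwise $|Q|\le\eta$ confines $s^k$ to an interval of length $2\eta^{1/k}$.

Integrating over the variables with index $J$, then $J-1$, and so on, we find that \eqref{Qj} has probability at most $C\rho^{J/(8k)}=C\ep^{2^kq}$. With \eqref{box}, this proves the proposition.
\end{proof}

\section{Malliavin calculus near the terminal time}\label{sec5}

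Throughout this section we assume (A1) and (A2).

\subsection{Notation and the key estimate}
Let $0<\delta\le t\le1$ and $s=t-\delta$. Write $S$ for $S_{s,t}$, viewed in $T^N$. Let $\nabla$ be $D$ followed by the orthogonal projection onto $\CM_s^\perp$, and put
\[
\Theta=S^{-1}\nabla S=\sum_{1\le|v|\le N}\Theta^v\,v .
\]
Each $\Theta^v$ is an $\CM$-valued polynomial, and $\|\Theta^v\|_{L^r}\le C\delta^{\alpha|v|}$ by \eqref{sig}. For a linear form $\varphi$ on $T^N$ we write $\varphi(\Theta)=\sum_v\varphi(v)\Theta^v$.

\begin{proposition}\label{key}
For integers $k\ge0$ and $q\ge1$ there is $B=B(k,q,\alpha,\beta)$ with the following property. Let $N>k$ and $R\ge1$. Let $\varphi$ be a linear form on $T^N$ with $|\varphi(v)|\le R$ for all words $v$, and suppose that $|\varphi(\mathfrak b)|\ge1/R$ for a bracket
\[
\mathfrak b=[\cdots[[e_{i_0},e_{i_1}],e_{i_2}],\dots,e_{i_k}],\qquad1\le i_0,\dots,i_k\le d.
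\]
Then, for $\ep\le\delta^B$,
\[
\bP(\|\varphi(\Theta)\|\le\ep)\le C\ep^q+O(\delta^\infty).
\]
The constants may depend on $N$ and $R$, but not on $\varphi$, $t$, $\delta$ or $\ep$.
\end{proposition}

This is a statement about the driver alone, and $B$ does not depend on $N$. We first deduce the main theorem from it.

\subsection{Proof of Theorem~\ref{main}}
Fix $\chi\in C_c^\infty(\cO)$ and $q\ge1$, and let $f(x)=\eta\cdot x$ with $|\eta|=1$. By compactness there are $k_0$ and $c>0$ such that, for every $x\in\operatorname{supp}\chi$ and every $\eta$, some bracket $\mathfrak b$ as above with $k\le k_0$ satisfies $|V_{\mathfrak b}f(x)|\ge c$. Put $B=\max_{k\le k_0}B(k,q+n,\alpha,\beta)$. For small $\ep>0$ let
\[
\lambda=\ep^{-5},\qquad\delta=\ep^{1/(2B)},
\]
and choose $N>k_0$, independent of $\ep$, with $\delta^{\alpha N}\le\ep^{q+5}$. We shall prove that
\begin{equation}\label{fourier}
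\bigl|\bE[\chi(y_t)e^{i\lambda f(y_t)}]\bigr|\le C\ep^q\qquad\text{if }\delta\le t,
\end{equation}
with $C$ independent of $t$, $\eta$ and $\ep$. This says that the Fourier transform of $\chi$ times the law of $y_t$ is $O(\lambda^{-q/5})$ at frequencies $\lambda\ge t^{-10B}$. It is bounded by $\|\chi\|_\infty$ at all frequencies. As $q$ is arbitrary, smoothness and \eqref{poly} follow by Fourier inversion.

\emph{Step 1: reduction to a polynomial phase.} Put $\cT g=\sum_{|v|\le N}S^vV_vg(y_s)$. By \eqref{euler} and the choice of $N$, we may replace $\chi(y_t)$ and $f(y_t)$ in \eqref{fourier} by $\cT\chi$ and $\cT f$. The Wiener space is the product of its parts corresponding to $\CM_s$ and $\CM_s^\perp$, and $y_s$ depends only on the first part. We use Malliavin calculus in the second part, with gradient $\nabla$ and divergence $\nabla^*$. By \eqref{sig}, $\cT\chi$, $\nabla\cT f$ and all their $\nabla$-derivatives are bounded in every $L^r$.

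Let $G=\|\nabla\cT f\|^2$. Let $\psi\colon\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[4,\infty)$. Define
\[
Z_0=\psi(G/\ep^2)\,\cT\chi,\qquad Z_{j+1}=\nabla^*\bigl(Z_j\,G^{-1}\nabla\cT f\bigr).
\]
All $Z_j$ vanish on $\{G<\ep^2\}$. Each step introduces one factor $G^{-1}$ and one derivative, and each of these costs at most $\ep^{-2}$. Hence $\|Z_j\|_{L^1}\le C\ep^{-4j}$, and $q$ integrations by parts give
\[
|\bE[Z_0e^{i\lambda\cT f}]|=\lambda^{-q}|\bE[Z_qe^{i\lambda\cT f}]|\le C\ep^q.
\]
In the part carrying the factor $1-\psi(G/\ep^2)$, we replace $\cT\chi$ by $\chi(y_t)$ again. It then remains to prove
\begin{equation}\label{remain}
\bP\bigl(y_t\in\operatorname{supp}\chi,\ \|\nabla\cT f\|\le2\ep\bigr)\le C\ep^q.
\end{equation}

\emph{Step 2: freezing the end point.} Since $\nabla S=S\Theta$,
\[
\nabla\cT f=\sum_{1\le|v|\le N}\Theta^v\sum_{|u|\le N-|v|}S^uV_u(V_vf)(y_s).
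\]
For $x\in\R^n$ define $\varphi_x$ by $\varphi_x(v)=V_vf(x)$ for non-empty words, and by $0$ on the empty word. Applying \eqref{euler} to the inner sum gives
\[
\|\nabla\cT f-\varphi_{y_t}(\Theta)\|_{L^1}\le C\delta^{\alpha(N+1)}\le C\ep^{q+5}.
\]
So this difference has norm at most $\ep$ outside an event of probability $C\ep^q$. The Lipschitz constant of $x\mapsto\varphi_x(\Theta)$ is at most $C\sum_v\|\Theta^v\|$, which is at most $1$ on an overwhelming event. Take an $\ep$-net of $\operatorname{supp}\chi$ with at most $C\ep^{-n}$ points. The probability in \eqref{remain} is then at most
\[
C\ep^{-n}\sup_{x\in\operatorname{supp}\chi}\bP(\|\varphi_x(\Theta)\|\le4\ep)+C\ep^q.
\]
Each $\varphi_x$ is deterministic and satisfies the hypothesis of Proposition~\ref{key}, with a common $R$. Also $4\ep\le\delta^B$ for small $\ep$. So the supremum is $O(\ep^{q+n})$, which proves \eqref{remain}.\qed

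\subsection{Proof of Proposition~\ref{key}}
We may assume that $\delta$ is small. Then $F=\varphi(\Theta)$ satisfies $\|F\|_{L^2}\le1$. Our aim is to find a diagonal in $D^kF$.

\emph{Step 1: scales and directions.} Let $M=M(k,q)$ and $L=(k+1)M$. Fix $A\ge2$ with $A(2\alpha-\beta)>L\beta$, and put
\[
\delta_l=\delta^{A^{l-1}},\qquad t_l=t-\delta_l\qquad(1\le l\le L).
\]
Divide the indices into $M$ consecutive groups by writing $l(j,b)=(j-1)(k+1)+b+1$, where $1\le j\le M$ and $0\le b\le k$. To the index $l=l(j,b)$ we attach the letter $e(l)=e_{i_b}$.

By (A2)(i), \eqref{sig} and $\alpha<\alpha_0$, the following holds for all $l$ on an overwhelming event. First, $\lambda_{\min}(\Gamma_{t,\delta_l})\ge\delta_l^{2\beta}$. Second, for $1\le|v|\le N$, the coefficient $S^v_{t_l,t}$ and all its derivatives have norm at most $\delta_l^{\alpha|v|}$. Fix $w$ in this event. We can choose
\[
h_l\in\mathfrak K_{t,\delta_l}\qquad\text{with}\qquad D_{h_l}X_t(w)=e(l),\qquad\|h_l\|\le\delta_l^{-\beta}.
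\]
From now on the $h_l$ are constant vectors, $\partial_l$ is the derivative along $h_l$, and all derivatives are evaluated at $w$. The symbol $o(1)$ stands for a quantity bounded by a deterministic function of $\delta$ which tends to $0$.

\emph{Step 2: mixed derivatives of the signature.} We claim that, for $l_1<\dots<l_j$,
\begin{equation}\label{mixed}
\partial_{l_1}\cdots\partial_{l_j}S=e(l_1)\cdots e(l_j)+o(1).
\end{equation}
For $j=0$ this says that $S=1+o(1)$, which is true. Let $j\ge1$ and $l=l_j$. We have $S=S_{s,t_l}S_{t_l,t}$. The first factor is $\cF_{t_l}$-measurable and $h_l\perp\CM_{t_l}$. Therefore
\begin{equation}\label{adapt}
\partial_lS=S\,S_{t_l,t}^{-1}\,\partial_lS_{t_l,t}=S\,(\partial_lX_t+R_l),
\end{equation}
where $R_l$ collects the levels $\ge2$ of $S_{t_l,t}^{-1}\partial_lS_{t_l,t}$. This identity of polynomials holds for all directions orthogonal to $\CM_{t_l}$, and may be differentiated further.

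Let $\partial_I$ be a product of distinct derivatives with indices less than $l$. By Step 1 and the choice of $A$,
\[
|\partial_IR_l|\le C\delta_l^{2\alpha-\beta}\delta_{l-1}^{-L\beta}=o(1),
\]
where the last factor is absent if $l=1$. By (A2)(ii), $\partial_I\partial_lX_t=0$ unless $I$ is empty. Now apply $\partial_{l_1}\cdots\partial_{l_{j-1}}$ to \eqref{adapt} and use the Leibniz rule. By induction, the derivatives of $S$ which appear are bounded. The only term which is not $o(1)$ is $(\partial_{l_1}\cdots\partial_{l_{j-1}}S)\,e(l)$. This proves \eqref{mixed}.

\emph{Step 3: the diagonal.} The main terms in \eqref{mixed} are the corresponding derivatives at $u=0$ of
\[
\Sigma(u)=e^{u_1e(1)}\cdots e^{u_Le(L)}.
\]
For distinct $l_0,\dots,l_k$, the quantity $\partial_{l_1}\cdots\partial_{l_k}(S^{-1}\partial_{l_0}S)$ is a fixed polynomial in the derivatives which occur in \eqref{mixed}. Up to $o(1)$, it therefore equals the same quantity for $\Sigma$. Now
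\[
\Sigma^{-1}\partial_{u_{l_0}}\Sigma=\Sigma_{>}^{-1}\,e(l_0)\,\Sigma_{>},\qquad
\Sigma_{>}=e^{u_{l_0+1}e(l_0+1)}\cdots e^{u_Le(L)}.
\]
This does not depend on $u_l$ for $l<l_0$. If $l_0<l_1<\dots<l_k$, its derivative in $u_{l_1},\dots,u_{l_k}$ at $0$ is $[\cdots[e(l_0),e(l_1)],\dots,e(l_k)]$. Since $\langle h_{l_0},F\rangle=\varphi(S^{-1}\partial_{l_0}S)$, we conclude that
\[
\bigl\langle h_{l(j,0)},D^kF(h_{l(j_1,1)},\dots,h_{l(j_k,k)})\bigr\rangle=
\begin{cases}
\varphi(\mathfrak b)+o(1)&\text{if all }j_b=j,\\
o(1)&\text{if some }j_b<j,\\
O(1)&\text{in all cases.}
\end{cases}
\]
For a large constant $R_0$, put
\[
g_j=R_0^{kj}\varphi(\mathfrak b)^{-1}h_{l(j,0)},\qquad h^b_j=R_0^{-j}h_{l(j,b)}\quad(1\le b\le k).
\]
With these vectors the diagonal entries are $1+o(1)$. The entries with some $j_b<j$ remain $o(1)$. All other entries are $O(1/R_0)$. Choose $R_0$ large and then $\delta$ small. Then $D^kF(w)$ has an $(M,\sigma)$-diagonal with $\sigma=\delta_L^{\beta+1}$. Proposition~\ref{ball} now gives the assertion, with $B=8(k+1)^2(\beta+2)A^{L-1}$.\qed

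\section{Off-diagonal short time asymptotics}\label{sec6}

In this section we assume (A1)--(A3) and prove Theorem~\ref{exp}. We use the Laplace method with a finite dimensional splitting, as in \cite{Bis,BA}, and we scale the chaos components as in \cite{HW}. Theorem~\ref{main} takes the place of the Kusuoka--Stroock type estimate in \cite{IN}.

\subsection{The scaled and shifted equation}
Put
\[
\cN(w)=1+\max_{k,\ 0\le j<mk}\Bigl(\sup_{s<t}\frac{\|D^j\X^k_{s,t}(w)\|}{|t-s|^{k\alpha}}\Bigr)^{1/(mk-j)}+\max_\gamma|\langle\gamma,w\rangle|.
\]
Here $s,t$ are rational, and $\gamma$ runs over the minimizers in (A4). The last term is omitted when (A4) is not assumed. The derivatives $D^j\X^k$ satisfy the differentiated Chen relations and \eqref{sig}. Kolmogorov's chaining argument therefore shows that $\cN<\infty$ a.s. By \eqref{taylor},
\begin{equation}\label{Nshift}
\cN(w+h)\le C(\cN(w)+\|h\|),
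\end{equation}
so $\cN$ has a Gaussian tail by Borell's inequality. The Chen and shuffle relations are identities between polynomials, so they hold together with all their derivatives. Thus on an $\CM$-invariant set of full measure, $\X$ extends by continuity to a weakly geometric rough path, and so does
\[
\X(\ep,h;w)^k=\sum_{j=0}^{mk}\frac{\ep^{mk-j}}{j!}D^j\X^k(w)(h,\dots,h)\qquad(\ep\in\R,\ h\in\CM).
\]
Indeed, this equals $\ep^{mk}\X^k(w+h/\ep)$ for $\ep\ne0$. At $\ep=0$ it equals $\X[h]^k$.

Let $Y(\ep,\zeta,h;w)$ be the value at time $1$ of the solution driven by $\X(\ep,h;w)$, with drift $\ep^2\zeta V_0$. Then $Y(0,\zeta,h;w)=\Phi(h)$, and
\begin{equation}\label{shift}
Y(\ep,\zeta,h;w+g)=Y(\ep,\zeta,h+\ep g;w)\qquad(g\in\CM).
\end{equation}
By self-similarity, $y_t$ has the law of $y^\ep:=Y(\ep,\ep^\kappa,0;w)$, where $\ep=t^{H/m}$.

We apply Lemma~\ref{smooth} in the variables $(\ep\cN,\zeta,h)$. It shows that $Y$ is smooth and that
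\begin{equation}\label{Ybound}
\|\partial_\ep^i\partial_\zeta^jD_h^lY\|\le C\cN^i\qquad(i+j+l\ge1)
\end{equation}
for $|\ep|\cN\le1$, $0\le\zeta\le1$ and bounded $h$. In particular $\Phi$ is smooth.

The map $\Phi$ is also weakly sequentially continuous. Each $\X[h]^k_{s,t}$ is given by a Hilbert--Schmidt tensor, so it is weakly sequentially continuous in $h$. By \eqref{sig}, $\X[h]$ is bounded in the $\alpha_0$-H\"older norm for bounded $h$. Interpolation gives convergence in the $\alpha$-H\"older topology, in which the solution map is continuous.

\subsection{Localization around the minimizers}
Assume (A4), and let $\gamma$ be a minimizer. Let $\mathfrak N$ be the range of $D\Phi(\gamma)^*$. It has dimension $n$ and contains $\gamma$. Let $\pi$ be the orthogonal projection onto $\mathfrak N$, and put $w^\perp=w-\pi w$. Then $\pi w$ is a standard Gaussian vector in $\mathfrak N$, independent of $w^\perp$. By \eqref{Nshift}, $\cN^\perp:=\cN(w^\perp)$ has a Gaussian tail. By \eqref{shift}, $y^\ep=Y(\ep,\ep^\kappa,\ep\pi w;w^\perp)$.

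By \eqref{Ybound} and the inverse function theorem, there are small $\rho_0,\rho_1,\eta_0>0$ with the following property. If $|\ep|\cN^\perp\le\rho_1$, the map $v\mapsto Y(\ep,\zeta,\gamma+v;w^\perp)$ is a diffeomorphism from $\{v\in\mathfrak N\mid|v|<\rho_0\}$ onto an open set containing the closed ball $\mathcal B\subset\cO$ with centre $a'$ and radius $\eta_0$. On $\mathcal B$, its inverse $v(\ep,\zeta,x)$ satisfies
\begin{equation}\label{vbound}
|\partial_\ep^i\partial_\zeta^j\partial_x^lv|\le C(\cN^\perp)^i.
\end{equation}
For $0<\rho\le\rho_1$ define the event
\[
U_\gamma=\{\ep\cN^\perp\le\rho,\ |\ep\pi w-\gamma|<\rho_0\}.
\]
On $U_\gamma$ we have $\langle\gamma',\ep w\rangle=\langle\gamma',\gamma\rangle+O(\rho_0+\rho_1)$ for every minimizer $\gamma'$. So the events $U_\gamma$ are disjoint if $\rho_0$ and $\rho_1$ are small. Integrating over $\pi w$, we see that the measure $\bP(y^\ep\in\cdot\,;U_\gamma)$ has on $\mathcal B$ the density
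\begin{equation}\label{local}
p_\gamma(x)=\frac1{(2\pi\ep^2)^{n/2}}\,\bE\Bigl[\exp\Bigl(-\frac{|\gamma+v|^2}{2\ep^2}\Bigr)|\det\partial_xv|\,;\ \ep\cN^\perp\le\rho\Bigr],
\end{equation}
where $v=v(\ep,\ep^\kappa,x)$.

\begin{lemma}\label{loc}
For every $\rho\in(0,\rho_1]$ there is $c>0$ such that, for small $t$,
\[
0\le p_t(a,a')-\sum_\gamma p_\gamma(a')\le e^{-(E+c)/\ep^2}.
\]
\end{lemma}

\begin{proof}
Let $\rho'>0$. There are $c'>0$ and $0<\eta<\eta_0$ such that the conditions $\|h\|^2/2\le E+c'$ and $|\Phi(h)-a'|\le2\eta$ imply $\|h-\gamma\|\le\rho'$ for some minimizer $\gamma$. Indeed, let $\limsup\|h_j\|^2/2\le E$ and $\Phi(h_j)\to a'$. Any weak limit point of $(h_j)$ is a minimizer. The norms then converge along the subsequence, so the convergence is strong.

Choose $R$ such that, with probability at least $1/2$, $\cN(w)\le R$ and $|\pi w|\le R$ for each of the projections $\pi$. By Borell's inequality, outside an event of probability $e^{-(E+c')/\ep^2}$ we have $w=w_0+h/\ep$, where $w_0$ satisfies these bounds and $\|h\|^2/2\le E+c'$. By \eqref{shift} and \eqref{Ybound}, $y^\ep=\Phi(h)+O(\ep)$.

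If in addition $|y^\ep-a'|\le\eta$, then $\|h-\gamma\|\le\rho'$ for some $\gamma$. For this $\gamma$,
\[
|\ep\pi w-\gamma|\le\rho'+\ep R,\qquad\ep\cN(w^\perp)\le C(\rho'+\ep R).
\]
So $w\in U_\gamma$ if $\rho'$ was chosen small enough.

The function $u=p_t(a,\cdot)-\sum_\gamma p_\gamma$ is non-negative on $\mathcal B$. We have shown that its integral over the ball of radius $\eta$ about $a'$ is at most $e^{-(E+c')/\ep^2}$. By \eqref{poly}, \eqref{vbound} and \eqref{local}, each of its $C^j$ norms on this ball is bounded by a power of $1/\ep$. The interpolation inequality
\[
|u(a')|\le C\|u\|_{L^1}^{j/(j+n)}\|u\|_{C^j}^{n/(j+n)},
\]
with $j$ large, completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{exp}}
For (1), let $0<E'<E$; the case $E=0$ follows from \eqref{poly}. By weak continuity, $\Phi$ stays away from $a'$ on $\{\|h\|^2/2\le E'\}$. The proof of Lemma~\ref{loc}, with no local terms, gives $\limsup\ep^2\log p_t(a,a')\le-E'$.

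For (2), it suffices by Lemma~\ref{loc} to expand each $p_\gamma(a')$ for one small $\rho$. Let $\zeta_0=\lim_{\ep\searrow0}\ep^\kappa\in\{0,1\}$, and put
\[
Y_j(w)=\frac1{j!}\partial_\ep^jY(0,\zeta_0,\gamma;w)\qquad(j=1,2).
\]
These lie in $L^2$ by \eqref{Ybound}. The first one does not depend on $\zeta_0$, because the drift is of order $\ep^2$.

We identify $Y_1$ and $Y_2$ by means of the following fact: if $Z\in L^2$ has chaos kernels $f_i$, then $\bE[Z(w+g)]=\sum_i\langle f_i,g^{\otimes i}\rangle$. By \eqref{shift}, $Y_1(w+g)=Y_1(w)+D\Phi(\gamma)g$. By the parity in (A3), $Y_1$ is odd. Hence $Y_1(w)=\langle D\Phi(\gamma),w\rangle$, and so $Y_1(w^\perp)=0$.

Again by \eqref{shift}, $Y_2(w+g)$ is a quadratic polynomial in $g$, with leading part $\frac12D^2\Phi(\gamma)(g,g)$. Therefore $Q:=\nu\cdot Y_2(w^\perp)$ belongs to $\cP_2$, and $D^2Q$ is the compression of $\nu\cdot D^2\Phi(\gamma)$ to $\ker D\Phi(\gamma)$. This operator is Hilbert--Schmidt. By (A4) its eigenvalues are less than $1$, so their supremum is less than $1$. Consequently
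\begin{equation}\label{expQ}
\bE[e^{rQ}]<\infty\qquad\text{for some }r>1.
\end{equation}

Now put $x=a'$ in $v$, and differentiate the relation $Y(\ep,\zeta,\gamma+v;w^\perp)=a'$ at $\ep=0$. We find $v=\partial_\ep v=0$ there, and $\frac12D\Phi(\gamma)\partial_\ep^2v=-Y_2(w^\perp)$ for $\zeta=\zeta_0$. Define
\[
\Psi(\ep,\zeta)=-\ep^{-2}\bigl(\langle\gamma,v\rangle+\tfrac12|v|^2\bigr).
\]
By Taylor's formula and \eqref{vbound}, $\Psi$ is smooth up to $\ep=0$, with $|\partial_\ep^i\partial_\zeta^j\Psi|\le C(\cN^\perp)^{i+2}$. Since $\gamma=D\Phi(\gamma)^*\nu$, we have $\Psi(0,\zeta_0)=Q$. Formula \eqref{local} becomes
\[
(2\pi)^{n/2}\ep^ne^{E/\ep^2}p_\gamma(a')=\bE\bigl[\mathcal I(\ep,\ep^\kappa)\,;\ \ep\cN^\perp\le\rho\bigr],
\qquad\mathcal I=e^\Psi|\det\partial_xv|.
\]

Suppose that $\ep\cN^\perp\le\rho$ and $|\ep^\kappa-\zeta_0|\le\rho$. On the segment from $(0,\zeta_0)$ to $(\ep,\ep^\kappa)$ we have $\Psi\le Q+C\rho(\cN^\perp)^2$, with $C$ independent of $\rho$. So on this segment each derivative of $\mathcal I$ is bounded by a constant times
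\[
(\cN^\perp)^{i}\exp\bigl(Q+C\rho(\cN^\perp)^2\bigr)
\]
for some $i$. By \eqref{expQ} and the Gaussian tail of $\cN^\perp$, we can fix $\rho$ so small that these variables lie in $L^{r'}$ for some $r'>1$ and all $i$.

Expand $\mathcal I$ at $(0,\zeta_0)$ to order $J-1$. The remainder contributes $O((\ep+|\ep^\kappa-\zeta_0|)^J)$. In the other terms, removing the restriction $\ep\cN^\perp\le\rho$ costs $O(\ep^\infty)$. This gives a full expansion in the powers $\ep^{i+j\kappa}$. Summing over the minimizers proves (2), with
\[
c_0=(2\pi)^{-n/2}\sum_\gamma\det\bigl(D\Phi(\gamma)D\Phi(\gamma)^*\bigr)^{-1/2}\,\bE[e^{Q}]>0,
\]
where $Q$ depends on $\gamma$.\qed

\section{Examples}\label{sec7}

The first two examples prove Corollary~\ref{cor}.

\begin{example}[Gaussian drivers]\label{exfbm}
Let $X$ be a continuous centred Gaussian process with its natural filtration. Suppose that the lifts of its piecewise linear approximations converge in probability to an $\alpha$-H\"older rough path. This canonical lift satisfies (A1), so Theorem~\ref{main} applies as soon as \eqref{lnd} holds.

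For fBm, local non-determinism \cite{Pitt} gives $\operatorname{Cov}(X_t\mid\cF_s)\ge c(t-s)^{2H}I$. By Remark~\ref{gauss}, (A2) holds for every lift with $\alpha>H/2$. The canonical lift exists for $H>1/4$, and it satisfies (A3) with $m=1$ when $H\le1/2$.

For $H<1/2$, use the Volterra representation $X_t=\int_0^tK_H(t,u)\,dW_u$, with $\CM=L^2([0,1];\R^d)$ and $\CM_t=L^2([0,t];\R^d)$. For $k\le\lfloor1/H\rfloor$ consider the iterated Stratonovich integrals
\begin{equation}\label{NTlift}
\X^k_{0,t}=\int_{0<u_1<\dots<u_k<t}K_H(t,u_1)\cdots K_H(t,u_k)\circ dW_{u_1}\otimes\cdots\otimes\circ dW_{u_k},
\end{equation}
and put $\X_{s,t}=\X_{0,s}^{-1}\X_{0,t}$. Nualart and Tindel \cite[Theorem~1.1]{NT} proved that this is a weakly geometric rough path above $X$, which is $\alpha$-H\"older for every $\alpha<H$. It is adapted, and its level $k$ has degree and parity $k$. It is self-similar because $K_H(ct,cu)=c^{H-1/2}K_H(t,u)$. So (A1)--(A3) hold with $m=1$.
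\end{example}

\begin{example}[Hermite processes]
Let $m\ge2$ and $1/2<H<1$. Put $\tau=\frac12+\frac{1-H}m$ and $\mathsf k(s,x)=(s-x)_+^{-\tau}$. The Hermite process \cite{Tud} is the multiple Wiener integral
\[
X_t=c_{m,H}\,I_m\Bigl(\int_0^t\mathsf k(s,\cdot)^{\otimes m}\,ds\Bigr),
\]
with $\CM=L^2(\R)$ and $\CM_t=L^2((-\infty,t])$. It is $H$-self-similar, has stationary increments, and is $\alpha$-H\"older for $1/2<\alpha<H$. The rough path has a single level, and (A1) and (A3) are clear. We verify (A2) with $\beta=1$ for $d=1$. For independent components one takes direct sums.

Write $\mathcal Rh(s)=\int\mathsf k(s,x)h(x)\,dx$. Let $\mathfrak K_{t,\delta}$ be the closure of the space of bounded $h$ which are supported in $[t-\delta,t]$ and satisfy $\mathcal Rh=0$ on $[t-\delta/2,t]$. We have
\[
D^2X_t(h,h')=c_{m,H}\,m(m-1)\,I_{m-2}\Bigl(\int_0^t\mathcal Rh(s)\,\mathcal Rh'(s)\,\mathsf k(s,\cdot)^{\otimes(m-2)}\,ds\Bigr).
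\]
In the situation of (A2)(ii), the product $\mathcal Rh\,\mathcal Rh'$ vanishes on $[0,t]$. So (ii) holds.

By scaling and translation, $\Gamma_{t,\delta}$ has the law of $\delta^{2H}\|F\|^2$, where $F$ is the projection of $DX_1$ onto $\mathfrak K_{1,1}$. Given $M$, choose smooth functions $\phi_1,\dots,\phi_M\ge0$ with disjoint supports in $(0,1/2)$ and $\int\phi_j^m=1$. Abel's equation $\mathcal Rh_j=\phi_j$ on $[0,1]$ has a bounded solution supported in $[0,1]$, and $h_j\in\mathfrak K_{1,1}$. Then
\[
\langle h_j,D^{m-1}F(h_{j_1},\dots,h_{j_{m-1}})\rangle=c_{m,H}\,m!\,\mathbf 1_{\{j_1=\dots=j_{m-1}=j\}}.
\]
Proposition~\ref{ball} gives $\bP(\|F\|\le\ep)=O(\ep^\infty)$. Taking $\ep=\delta^{1-H}$ proves (i).
\end{example}

Next we give two cases in which (A4) holds for fBm with $H\le1/4$.

\begin{example}
Use the lift \eqref{NTlift}, and suppose first that $V_1(a),\dots,V_d(a)$ span $\R^n$. Then $D\Phi(0)h=\sum_iV_i(a)X[h]^i_1$ is onto. For $a'$ close to $a$, the part of $\Phi^{-1}(a')$ near $0$ is a graph over $\ker D\Phi(0)$. On this graph $\|h\|^2$ is uniformly convex and has a small minimum. So (A4) holds, with a single minimizer.

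Now take the Heisenberg fields $V_1=\partial_1+2x^2\partial_3$ and $V_2=\partial_2-2x^1\partial_3$, with $a=0$ and any drift. The change of time $u\mapsto\int_0^uK_H(1,r)^2\,dr$ in \eqref{NTlift} induces a unitary map of $\CM$. It identifies $\Phi$ with the end point map for Brownian motion. Hence (A4) holds whenever $a'$ is off the vertical axis, which is the classical cut locus. The fields can be made $C_b^\infty$ by cutting them off outside a large ball, and this does not affect (A4).
\end{example}

\begin{remark}\label{sharp}
The cut-off Heisenberg fields also show that the hypotheses of Theorem~\ref{main} are needed. Take $V_0=0$ and $1/3<\alpha<1/2$. If the area of $\X_{0,1}$ vanishes almost surely, then $y_1$ lies in the plane $\{x^3=0\}$, near the origin, with positive probability. This happens in the following two cases.
\begin{enumerate}
\item Take the Brownian rough path and replace its area $A_{s,t}$ by $A_{s,t}-(t-s)A_{0,1}$. All hypotheses hold except adaptedness.
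\item Take an fBm with $H>2\alpha$, and put $\X_{s,t}=\exp(-X_s)\exp(X_t)$, truncated at level $2$. Then (A1) holds, and the bound in \eqref{lnd} holds with $\beta=H$, which can be arbitrarily close to $2\alpha$.
\end{enumerate}
\end{remark}

\appendix
\section{Technical lemma}\label{app}

The following lemma was used in the proof of Proposition~\ref{ball}. It extracts an exactly triangular block from an almost diagonal one.

\begin{lemma}\label{tri}
Let $k,J\ge1$ and $M>kJ^k$. Let $T_1,\dots,T_M$ be $k$-linear forms on $\R^M$ such that
\[
|T_i(x^1,\dots,x^k)-x^1_i\cdots x^k_i|\le\tfrac12\qquad\text{for all }x^1,\dots,x^k\in[-1,1]^M.
\]
Then there are vectors $u^b_j\in[-1,1]^M$ and indices $i_j$ $(1\le j\le J$, $1\le b\le k)$ such that
\[
|T_{i_j}(u^1_j,\dots,u^k_j)|\ge\tfrac12,\qquad
T_{i_j}(u^1_{j_1},\dots,u^k_{j_k})=0\quad\text{if }\max_bj_b>j.
\]
\end{lemma}

\begin{proof}
Suppose that the vectors and indices have been chosen for all subscripts less than $j$. We choose $u^1_j,\dots,u^k_j$ in this order. On $u^b_j$ we impose the conditions
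\[
T_{i_{j'}}(u^1_{j_1},\dots,u^{b-1}_{j_{b-1}},u^b_j,u^{b+1}_{j_{b+1}},\dots,u^k_{j_k})=0
\]
for all $j'<j$, $j_1,\dots,j_{b-1}\le j$ and $j_{b+1},\dots,j_k<j$. These are at most $J^k$ homogeneous linear conditions, and they involve only vectors already chosen.

Let $u^b_j$ be an extreme point of the intersection of $[-1,1]^M$ with the subspace which they define. At most $J^k$ of its coordinates differ from $\pm1$. Otherwise the subspace would contain a non-zero vector supported on those coordinates, and $u^b_j$ would not be extreme. Since $M>kJ^k$, there is a coordinate $i_j$ at which all of $u^1_j,\dots,u^k_j$ equal $\pm1$. This gives the first assertion.

For the second, consider $T_{i_{j'}}(u^1_{j_1},\dots,u^k_{j_k})$ with $j=\max_bj_b>j'$. Its vanishing is one of the conditions imposed on $u^b_j$, where $b$ is the last slot with $j_b=j$.
\end{proof}

\end{document}
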